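\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[a4paper,margin=25mm]{geometry}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Per}{{\rm Per}}

\begin{document}

\title{Exponential mixing of equilibrium states of three-dimensional flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
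\maketitle

\begin{abstract}
We prove that, for an open and dense set of $C^\infty$ flows with positive entropy on a closed three-manifold, every ergodic measure of maximal entropy is exponentially mixing. Singularities are allowed. This follows from an alternative that holds for every $C^\infty$ three-dimensional flow and every H\"older potential whose variation is less than the entropy: an ergodic equilibrium state mixes exponentially unless the strong stable and strong unstable laminations are jointly integrable to infinite order on every horseshoe of its homoclinic class.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Exponential mixing for three-dimensional flows}

Let $X$ be a $C^\infty$ vector field, possibly with zeros, on a closed three-dimensional Riemannian manifold $M$, and let $\varphi^t$ be its flow. Given a continuous function $\vartheta:M\to\RR$, an invariant probability measure is an \textit{equilibrium state} of $\vartheta$ if it maximizes $h_\mu(\varphi^1)+\int\vartheta\dd\mu$. For $\vartheta\equiv0$ one gets the \textit{measures of maximal entropy}. We write $\Var(\vartheta)=\sup\vartheta-\inf\vartheta$, and $\|\cdot\|_\beta$ for the $\beta$-H\"older norm. An invariant measure $\mu$ is \textit{exponentially mixing} if for each $\beta\in(0,1]$ there are $C,c>0$ such that all $\beta$-H\"older functions $V_1,V_2:M\to\RR$ satisfy
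$$\left|\int V_1\cdot V_2\circ\varphi^t\dd\mu-\int V_1\dd\mu\int V_2\dd\mu\right|\le Ce^{-ct}\|V_1\|_\beta\|V_2\|_\beta,\qquad\forall t>0.$$

Hyperbolicity alone does not give a rate of mixing for a flow. Ruelle \cite{Rue83} and Pollicott \cite{Pol85} found mixing Axiom A flows with locally constant roof functions whose correlations decay slowly. Exponential mixing was proved by Dolgopyat \cite{Dol98} for Anosov flows with $C^1$, jointly non-integrable strong foliations, by Liverani \cite{Liv04} for contact Anosov flows, and by Tsujii-Zhang \cite{TZ23} for all mixing $C^\infty$ Anosov flows in dimension three. Dolgopyat's method extends to suspensions over expanding maps with infinitely many branches when the stable foliation is smooth enough \cite{BV05,AGY06,AM16}. Field-Melbourne-T\"or\"ok \cite{FMT07} obtained rapid, that is superpolynomial, mixing for an open and dense set of Axiom A flows.

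When only positive entropy is assumed, the situation is well understood for $C^\infty$ surface diffeomorphisms. Buzzi-Crovisier-Sarig \cite{BCS22,BCS25} showed that there are finitely many ergodic measures of maximal entropy and, by means of strong positive recurrence (SPR), that these mix exponentially up to a period. Luo-Yang \cite{LY26}, with a view to flows, extended exponential mixing to H\"older potentials whose variation is less than the entropy. For three-dimensional flows, finiteness is proved in \cite{Zan25,BLY} without singularities and in \cite{LL26,BCLLY} in general. The decay of correlations is singled out as a harder question in \cite{BCL}. The best general result is due to Li-Liu \cite{LL26}, who established the SPR property for these flows and deduced rapid mixing on an open and dense set.

In this paper we obtain the exponential rate.

\begin{Theorem}\label{Thm:MME}
Among the $C^\infty$ vector fields with positive topological entropy on a closed three-manifold, there is an open and dense set for which every ergodic measure of maximal entropy is exponentially mixing.
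\end{Theorem}

This comes from a statement with no genericity assumption. A \textit{horseshoe} is a transitive, locally maximal hyperbolic set $\Lambda$ of topological dimension one that contains no singularity and is not a single periodic orbit. Let $W^{ss}_{\rm loc}$ and $W^{uu}_{\rm loc}$ be its local strong stable and strong unstable manifolds. For nearby $p,p'\in\Lambda$ there are unique small $t_1,t_2$ such that $\varphi^{t_1}W^{ss}_{\rm loc}(p)$ meets $W^{uu}_{\rm loc}(p')$ and $\varphi^{t_2}W^{uu}_{\rm loc}(p)$ meets $W^{ss}_{\rm loc}(p')$. The \textit{temporal distance} is $\Delta(p,p')=t_1-t_2$. Joint integrability of the two laminations means that $\Delta=0$.

\begin{Definition}
A horseshoe $\Lambda$ is \emph{flat} if for every $k\ge1$ there is $C_k$ such that $|\Delta(p,p')|\le C_k\,d(p,p')^k$ for all nearby $p,p'\in\Lambda$.
\end{Definition}

We use the homoclinic relation between ergodic hyperbolic measures, as in \cite{BCS22,BCL,LL26}. A measure is \textit{homoclinically related} to a horseshoe, or to a periodic orbit, if it is related to the ergodic measures carried by that set.

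\begin{theoremalph}\label{Thm:A}
Let $X$ be a $C^\infty$ vector field on a closed three-manifold, let $\vartheta$ be a H\"older function with $\Var(\vartheta)<h_{\rm top}(X)$, and let $\mu$ be an ergodic equilibrium state of $\vartheta$. Then $\mu$ is exponentially mixing, or else every horseshoe homoclinically related to $\mu$ is flat.
\end{theoremalph}

No contact structure, invariant volume or regularity of the laminations is assumed. The second case cannot be removed: it contains the constant roof suspensions and the examples of Ruelle and Pollicott. We do not claim the converse statement, that flatness prevents exponential mixing.

The proof and its relation to earlier work are as follows.
\begin{itemize}
\item Starting from the SPR coding of \cite{LL26}, we induce at times around which all excursions are short. This represents $\mu$ by a Gibbs measure with exponential tails on a product set with uniform geometry (Section \ref{SEC:Model}). Exponential mixing then reduces to the decay of one oscillatory integral over pasts and futures.
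\item We expand the phase of this integral as a multiple of a \textit{template} plus a polynomial. Templates, this expansion, and the separate treatment of smooth templates are ideas of Tsujii \cite{Tsu18} and Tsujii-Zhang \cite{TZ23} for Anosov flows. Leclerc \cite{Lec24} adapted them to basic sets of area preserving surface maps. In our setting the measure may live on a Cantor set, the return times are unbounded, and we have no useful control of the polynomial.
\item These difficulties are handled by an uncertainty principle (Section \ref{SEC:FUP}) for finite-dimensional spaces of phases, which may contract at different rates in different directions. It requires the frequencies to be spread out at one scale only. Its cancellation step is that of Dolgopyat and Dyatlov-Jin \cite{DJ18}, see also \cite{BLT23}. A similar asymmetry of hypotheses appears in the flattening method of Khalil \cite{Kha23} and Baker-Khalil-Sahlsten \cite{BKS24}.
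\end{itemize}

\subsection{Criteria derived from Theorem \ref{Thm:A}}

Flatness can be ruled out by looking at one homoclinic orbit. Let $\cO$ be a hyperbolic periodic orbit with a transverse homoclinic orbit. For large $n$, let $\cO_n$ be the periodic orbit that follows the homoclinic excursion once and turns $n$ times around $\cO$.

\begin{theoremalph}[Periodic orbit criterion]\label{Thm:B}
Let $X,\vartheta,\mu$ be as in Theorem \ref{Thm:A}. Suppose that $\mu$ is homoclinically related to a hyperbolic periodic orbit $\cO$ having a transverse homoclinic orbit for which
\begin{equation}\label{eq:periods}
\limsup_{n\to\infty}\big|\Per(\cO_{n+1})-\Per(\cO_n)-\Per(\cO)\big|^{1/n}>0.
\end{equation}
Then $\mu$ is exponentially mixing.
\end{theoremalph}

Condition \eqref{eq:periods} is weaker than the ``good asymptotics'' along a homoclinic orbit from which rapid mixing is obtained in \cite{FMT07,LL26}. This leads to the next result, whose case $\vartheta\equiv0$ is Theorem \ref{Thm:MME}.

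\begin{theoremalph}[Open and dense exponential mixing]\label{Thm:C}
Let $\vartheta$ be a H\"older function on a closed three-manifold. Among the $C^\infty$ vector fields $X$ with $\Var(\vartheta)<h_{\rm top}(X)$, there is an open and dense set for which every ergodic equilibrium state of $\vartheta$ is exponentially mixing.
\end{theoremalph}

Theorem \ref{Thm:A} is proved in Section \ref{SEC:A}, and Theorems \ref{Thm:B} and \ref{Thm:C} in Section \ref{SEC:BC}.

\section{Product models for equilibrium states}\label{SEC:Model}

From now on $c,C$ are positive constants that may change from line to line, and $a\asymp b$ means $ca\le b\le Ca$. A family of functions is \textit{bounded in $C^\infty$} if it is bounded in every $C^k$. We denote by $\Psi^t$ the linear Poincar\'e flow on the normal bundle $X^\perp$.

\subsection{Strong positive recurrence and Gibbs shifts}

\begin{Theorem}[\cite{LL26}, building on \cite{BCL,BCS25}]\label{Thm:coding}
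Let $X,\vartheta,\mu$ be as in Theorem \ref{Thm:A}, and let $\mu_0$ be the measure of maximal entropy of a horseshoe homoclinically related to $\mu$. There are an irreducible countable Markov shift $\Sigma_0$, a H\"older roof function bounded away from $0$ and $\infty$, and a H\"older semiconjugacy $\pi$ from the suspension flow into $\{X\ne0\}$ such that:
\begin{enumerate}
\item[(a)] $\pi$ is finite-to-one over the sequences that repeat some symbol infinitely often in the future and some symbol infinitely often in the past;
\item[(b)] $\mu$ and $\mu_0$ are the projections of the suspensions of ergodic probability measures $\nu$ and $\nu_0$ on $\Sigma_0$, and $\nu$ is the equilibrium state of a H\"older potential for which $\Sigma_0$ is SPR;
\item[(c)] along $\pi$ there is a $\Psi$-invariant splitting $X^\perp=N^s\oplus N^u$, H\"older continuous on each cylinder, and there is $\chi_1>0$ such that on all periodic sequences the exponent along $N^s$ is at most $-\chi_1$ and the exponent along $N^u$ is at least $\chi_1$.
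\end{enumerate}
\end{Theorem}

Here are the sources of these assertions. The irreducible coding, item (a) and the lifts are \cite[Theorem A]{LL26}, applied with a hyperbolicity threshold small enough for both $\mu$ and $\mu_0$; see also \cite{BCLLY}. The SPR property is \cite[Theorem D]{LL26} combined with the SPR coding theorem of that paper. Item (c) belongs to the construction of \cite[Theorem 9.1]{BCL}, which \cite{LL26,BCLLY} carry over to singular flows: $N^s$ and $N^u$ are the directions of the invariant manifolds of the chain of Pesin charts that shadows a coded orbit. Note that $\mu$ has positive entropy, because $\Var(\vartheta)<h_{\rm top}(X)$.

We shall work with full shifts over countable alphabets $\cA$ having at least two letters. Write $\omega\in\cA^\ZZ$ as $(\xi,\eta)$, with \textit{past} $\xi=(\omega_i)_{i<0}$ and \textit{future} $\eta=(\omega_i)_{i\ge0}$. For a word $w$ with $|w|$ letters we have $\sigma^{|w|}(\xi,w\eta)=(\xi w,\eta)$. Let $[w]^-$ be the set of pasts ending with $w$, and $[w]^+$ the set of futures beginning with $w$.

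\begin{Definition}
A \emph{Gibbs shift} consists of a fully supported invariant probability measure $\nu$ on $\cA^\ZZ$ and a \emph{duration} $\ell:\cA\to[1,\infty)$, extended additively to words, such that
$${\rm d}\nu=\varrho(\xi,\eta)\dd\nu^-(\xi)\dd\nu^+(\eta),\qquad\sum_{a\in\cA}\nu[a]\,e^{c\ell(a)}<\infty .$$
Here $\nu^\pm$ are the marginals, and $\log\varrho$ is bounded and H\"older.
\end{Definition}

A Gibbs shift is ergodic and satisfies $\nu[vw]\asymp\nu[v]\nu[w]$. Conditioning on one letter at a time gives, for small $t>0$,
\begin{equation}\label{eq:moment}
\int e^{t\ell(\omega_0\cdots\omega_{n-1})}\dd\nu\le(1+Ct)^n .
\end{equation}
It follows that the duration of the wait for any given word has an exponential tail, in either direction of time.

The sequences in a cylinder that return to it infinitely often in both directions are the free concatenations of first return loops. They form the product of a set of pasts and a set of futures. Hence \textit{inducing on a cylinder} turns a Gibbs shift into a Gibbs shift. Inducing $(\Sigma_0,\nu)$ on a vertex also gives a Gibbs shift, with $\ell$ the number of symbols in a loop. Indeed, the induced measure is the Gibbs measure of a potential with exponentially decaying variations on a full shift, and the SPR property is the exponential tail condition \cite{Sar03,CS09}.

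\subsection{Models}

Let $I=[-1,1]$. Consider a Gibbs shift, a flow box with coordinates $(x,y,t)$ in which $X=\partial_t$, and the section $D=I\times I\times\{0\}$. Suppose we are given functions $g^s_\eta,\psi^s_\eta,g^u_\xi,\psi^u_\xi$ on $I$, bounded in $C^\infty$. They define curves in $D$,
$$W^s_\eta=\{(g^s_\eta(y),y)\},\qquad W^u_\xi=\{(x,g^u_\xi(x))\},$$
with tangent vectors $e^s=((g^s_\eta)',1)$ and $e^u=(1,(g^u_\xi)')$. The \textit{lifts} of these curves are the graphs $t=\psi^s_\eta(y)$ and $t=\psi^u_\xi(x)$ over them. We call these data a \textit{model} if the following five properties hold, together with their counterparts under time reversal, which exchanges past and future, $s$ and $u$, $x$ and $y$, and inverts holonomies.

\begin{enumerate}
\item[(M1)] We have $|(g^s_\eta)'|\le1/10$ and $\psi^s_\eta(0)=0$. The lift of $W^s_\eta$ is a piece of strong stable manifold, whose tangent vectors are contracted by $D\varphi^t$ by a factor at most $Ce^{-ct}$. Two curves $W^s_\eta$ are equal or disjoint, and infinitely many are distinct. The curves $W^s_\eta$ and $W^u_\xi$ meet at one point $p(\xi,\eta)=(x(\xi,\eta),y(\xi,\eta))$, which is interior to $D$.

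\item[(M2)] For each word $w$ and future $\eta$ there is a holonomy $F(z)=\varphi^{\tau(z)}(z)$ of the section, defined near $W^s_{w\eta}$, which maps $W^s_{w\eta}$ into $W^s_\eta$ and $p(\xi,w\eta)$ to $p(\xi w,\eta)$. These holonomies compose as the words do. There are numbers $\lambda^s_w$ with
$$e^{-C\ell(w)}\le\lambda^s_w\le e^{-c\ell(w)},\qquad\lambda^s_{vw}\asymp\lambda^s_v\lambda^s_w,$$
such that $F$ acts on $W^s_{w\eta}$ by $y\mapsto{\rm const}+\lambda^s_w\zeta(y)$. The functions $\zeta=\zeta_{w,\eta}$ are bounded in $C^\infty$, and $|\zeta'|\ge c$.

\item[(M3)] If $\eta,\eta'\in[w]^+$, then $\sup|g^s_\eta-g^s_{\eta'}|\le C\lambda^u_w$ and $\sup|\psi^s_\eta-\psi^s_{\eta'}|\le Ce^{-c\ell(w)}$.
\end{enumerate}
Here $\lambda^u_w$, given by the counterpart of (M2), measures the backward contraction of unstable curves. At $p(\xi,\eta)$, let $\alpha$ be the covector of $D$ whose graph is the plane spanned by the two strong directions. Thus $\alpha(e^s)=(\psi^s_\eta)'$ and $\alpha(e^u)=(\psi^u_\xi)'$. The \textit{template} is $T(\xi,\eta)=\alpha(\partial_x)$, so that
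\begin{equation}\label{eq:alpha}
\alpha=(\psi^s_\eta)'\dd y+T\cdot\big({\rm d}x-(g^s_\eta)'\dd y\big).
\end{equation}
\begin{enumerate}
\item[(M4)] There is $N_0$ with $(\lambda^s_w)^{N_0}\le\lambda^u_w$ for all $w$, such that for all $w,\eta,\xi$,
$$T(\xi w,\eta)=P(\zeta(y))+\lambda^u_w\big(h(y)+l(y)\,T(\xi,w\eta)\big),\qquad y=y(\xi,w\eta).$$
Here $P,h,l$ depend only on $(w,\eta)$, $P$ is a polynomial of degree at most $N_0$, the functions $h,l$ are bounded in $C^\infty$, and $|l|\ge c$.

\item[(M5)] Let $q(\omega)$ be the point of the lift of $W^s_\eta$ over $p(\omega)$. The flow time $r$ from $q(\omega)$ to $q(\sigma\omega)$ satisfies $r\asymp\ell(\omega_0)$.
\end{enumerate}
The \textit{measure of the model} is the image of the normalized suspension of $\nu$, with roof $r$, under $(\omega,t)\mapsto\varphi^tq(\omega)$.

We record some consequences. Interpolation between (M3) and the $C^\infty$ bounds gives $c_1\in(0,1)$ such that, for $\eta,\eta'\in[w]^+$ and every $\varepsilon>0$,
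\begin{equation}\label{eq:C1}
\|g^s_\eta-g^s_{\eta'}\|_{C^1}\le C_\varepsilon(\lambda^u_w)^{1-\varepsilon},\qquad\|\psi^s_\eta-\psi^s_{\eta'}\|_{C^1}\le C(\lambda^u_w)^{c_1}.
\end{equation}
Hence $p$, $T$ and the \textit{phase}
$$\Phi(\xi,\eta)=\psi^s_\eta(y(\xi,\eta))-\psi^u_\xi(x(\xi,\eta))$$
are bounded and H\"older on $\cA^\ZZ$. The flow permutes the strong manifolds. So $r$ depends only on $\eta$, and at the points $p(\omega)$ we have
\begin{equation}\label{eq:inv}
F^*\alpha=\alpha-{\rm d}\tau .
\end{equation}
For the same reason, the flow time between the points of the unstable lifts over $p(\xi,v\eta)$ and $p(\xi v,\eta)$ is a number $t(\xi,v)$ independent of $\eta$. Writing $r_n$ for Birkhoff sums, we get
\begin{equation}\label{eq:roof}
r_{|v|}(v\eta)=\Phi(\xi v,\eta)-\Phi(\xi,v\eta)+t(\xi,v).
\end{equation}
In particular $r$ is uniformly H\"older on the sets $[a]^+$. Finally,
\begin{equation}\label{eq:Delta}
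\Delta\big(p(\xi,\eta),p(\xi',\eta')\big)=\Phi(\xi,\eta)-\Phi(\xi',\eta)-\Phi(\xi,\eta')+\Phi(\xi',\eta').
\end{equation}
This is the sum of the increments of $\psi^u$ and $\psi^s$ around the quadrilateral cut out by the four curves.

\subsection{Existence of models}

\begin{Proposition}\label{Prop:model}
\begin{enumerate}
\item[(1)] In the setting of Theorem \ref{Thm:coding}, $\mu$ is the measure of a model such that $\mu_0$-almost every orbit meets $p(\cA^\ZZ)$.
\item[(2)] Let $\Lambda$ be a horseshoe with measure of maximal entropy $\mu_0$. For each orbit in $\Lambda$ there is a model with measure $\mu_0$ such that $p(\cA^\ZZ)$ is a dense subset of a neighborhood, in $\Lambda\cap D$, of a point of that orbit.
\end{enumerate}
\end{Proposition}

\begin{proof}
We prove (1), and treat (2) at the end.

\medskip\noindent\textit{Step 1: cuts.}
Induce on a vertex and then on a cylinder, both charged by $\nu_0$. Take the cylinder so small that the points $m(\omega)=\pi(\omega,0)$ lie in a small ball away from the zeros of $X$, and the angle between $N^s$ and $N^u$ at these points is bounded below. We obtain a Gibbs shift. We keep the names $\nu,\nu_0$ for the induced measures. By Kac's formula $\int\ell(\omega_0)\dd\nu_0<\infty$.

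Fix a small $\varepsilon>0$ and then a large $L$. Call $j\in\ZZ$ a \textit{cut} of $\omega$ if
$$\ell(\omega_{j+i})\le L+\varepsilon i\quad\text{and}\quad\ell(\omega_{j-1-i})\le L+\varepsilon i,\qquad\forall i\ge0 .$$
A letter of duration $\ell\le L$ prevents no cut. A letter of duration $\ell>L$ prevents at most $2\ell/\varepsilon$ positions from being cuts, all within distance $\ell/\varepsilon$ of its own. So for large $L$, the position $0$ is a cut with positive $\nu_0$-probability.

If none of $1,\dots,n$ is a cut, then either $\ell(\omega_i)\ge\varepsilon|i|/2$ for some $|i|>2n$, or the letters of duration greater than $L$ among $\omega_{-2n},\dots,\omega_{2n}$ have total duration at least $\varepsilon n/2$. The first event has exponentially small $\nu$-measure. By the argument for \eqref{eq:moment} and Markov's inequality, the second has measure at most $e^{-c\varepsilon n}(1+o(1))^{4n+1}$, where $c$ is independent of $L$ and $o(1)\to0$ as $L\to\infty$. So for large $L$ the gaps between cuts have an exponential tail. By \eqref{eq:moment}, so do their durations.

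Call a word \textit{tame} if each of its letters has duration at most $L+\varepsilon i$, where $i$ is the number of letters between it and the nearer end. The sequences with a cut at $0$ and infinitely many cuts on both sides are exactly the free concatenations of those tame words that do not split into two tame words, and the cuts are the junctions. These sequences form the product of a set of pasts and a set of futures. Therefore inducing on them gives a Gibbs shift.

\medskip\noindent\textit{Step 2: Pesin charts.}
Let $\omega$ have a cut at $0$. In this step we still use the letters from the beginning of Step 1. Let $\Theta(\omega)$ be the logarithm of the norm of $\Psi$ on $N^s$ between $m(\omega)$ and $m(\sigma\omega)$. Then $|\Theta(\omega)|\le C\ell(\omega_0)$. Since $D\varphi^t$ has Lipschitz constant at most $Ce^{Ct}$, we also have
$$|\Theta(\omega)-\Theta(\omega')|\le Ce^{C\ell(\omega_0)-cn}$$
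whenever $\omega'$ agrees with $\omega$ at $0$ and on words of duration at least $n$ on both sides of $0$.

Given $i<j$, compare the sum of $\Theta$ along $\omega_i\cdots\omega_{j-1}$ with its sum along the periodic sequence that repeats this word. All the letters involved have duration at most $\ell_*=L+\varepsilon(|i|+|j|)$. Those within duration $C\ell_*$ of the two ends contribute $O(\ell_*)$ to the difference, and the others contribute $O(1)$. The flow times differ by $O(1)$. By Theorem \ref{Thm:coding}(c), the sum of $\Theta$ is at most $C\ell_*$ minus $\chi_1$ times the flow time. The same argument applies to $N^u$. During one letter, norms, angles and the speed change by a factor at most $e^{C\ell_*}$.

Hence there is $\varepsilon'=C\varepsilon$, with $C$ independent of $\varepsilon$ and $L$, such that $m=m(\omega)$ satisfies, for all $t\le t'$,
\begin{gather*}
\|\Psi^{t'-t}|_{N^s(\varphi^tm)}\|,\ \|\Psi^{t-t'}|_{N^u(\varphi^{t'}m)}\|\le Ke^{-\chi_1(t'-t)+\varepsilon'(|t|+|t'|)},\\
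|X(\varphi^tm)|,\ \angle(N^s,N^u)(\varphi^tm)\ge K^{-1}e^{-\varepsilon'|t|}.
\end{gather*}
Let $K(m)\ge1$ be the best constant. It is bounded at cuts, and $K(\varphi^tm)\le e^{2\varepsilon'|t|}K(m)$.

For small $\varepsilon$, Pesin theory \cite{BP07} now applies along these orbits. We use it in the following form, with $\chi=\chi_1/4$. Each point $m$ is the center of a square chart transverse to $X$. The associated flow box parametrization is bounded in $C^\infty$. Its inverse is defined on a ball of radius $cK(m)^{-d_0}$ and has Lipschitz constant at most $CK(m)^{d_0}$, for an absolute constant $d_0$. This inverse is bounded in $C^\infty$ where $K$ is bounded. The holonomy from the chart at $m$ to the chart at $\varphi^1m$, and its flow time, have the form
\begin{equation}\label{eq:chart}
(x,y)\mapsto\big(xA(x,y),\,yB(x,y)\big),\qquad1+xyE(x,y).
\end{equation}
Here $A,B,E$ are bounded in $C^\infty$, the numbers $|A|$ and $1/|B|$ lie in $[e^\chi,C]$, and the same bounds hold for the expansion and the inverse contraction along the axes.

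These are the Lyapunov charts on the discs normal to $X$, rescaled by a power of $K(m)$ so that derivatives of order at least two are bounded. The lower bound on the speed keeps the singularities out of them (compare \cite{GY18}). Two further changes of coordinates give \eqref{eq:chart}. The first straightens the local stable and unstable manifolds, which are bounded in $C^\infty$ by the graph transform. The second slides the section along the flow so that the axes become strong manifolds.

\medskip\noindent\textit{Step 3: the curves.}
Choose $\omega^*$ in the support of the measure induced by $\nu_0$ on the shift of tame words. Let $D$ be a small square around $m(\omega^*)$ in its chart, rescaled to $I\times I$. Induce on a much smaller cylinder around $\omega^*$. This gives the final Gibbs shift. Let $p(\omega)$ be the projection of $m(\omega)$ to $D$ along the flow. By ergodicity, $\mu_0$-almost every orbit meets the image of $p$.

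The axes of the chart at $m(\omega)$ are strong manifolds with bounded geometry, and the directions of their projections are close to those for $\omega^*$. So they project to graphs across $D$ with small slopes, and they are graphs of small time functions over these. We translate them in time so that these functions vanish at $0$.

We take $\varepsilon$ so small that, along our orbits, the charts shrink more slowly than $e^{-\chi t/2}$. We also require them to shrink more slowly than the rate at which the H\"older property of $\pi$ brings together two orbits with the same future. By \eqref{eq:chart}, an orbit that stays in the charts for all positive times lies on their stable axes. This has two consequences. First, if $\omega,\omega'$ have the same future, then $p(\omega')$ lies on the stable graph of $\omega$. Second, the intersection of two stable graphs is open in both, so the graphs are equal or disjoint. Thus the stable graph depends only on $\eta$. Infinitely many of them are distinct, by Theorem \ref{Thm:coding}(a). This proves (M1).

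A return to the final cylinder either takes a very long time or, if $\omega^*$ is periodic, follows its orbit once. In both cases stable curves are contracted by a definite factor. Since the points $p(\omega)$ are very close to the center of $D$, stable curves are mapped into stable curves. The roof $r$ differs from the return time by the coboundary of a small function. So (M5) holds, and the measure of the model is $\mu$.

\medskip\noindent\textit{Step 4: the estimates.}
Fix $(\xi,w\eta)$, let $k$ be the integer part of the flow time along $w$, and use the charts at the times $n=0,\dots,k$ of this orbit. Since $K$ is bounded at both ends, the passages between $D$ and the first and last charts are bounded in $C^\infty$, as are their inverses. We count them as two more steps. At the origins, let $s_n\le Ce^{-\chi n}$ be the stable contraction from time $0$ to time $n$, and let $u_n$ be the inverse of the unstable expansion from time $n$ to time $k$.

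Follow a point $(0,y_n)$ of the stable axes. For $j\ge n$, the map $y_n\mapsto y_j$ is $O(e^{-\chi(j-n)})$ in every $C^i$. Summing logarithms gives the usual distortion bounds: the functions
$$y_n\mapsto\frac{s_n}{s_k}\,y_k,\qquad y_n\mapsto u_n^{-1}\prod_{j=n}^{k-1}A_j(0,y_j)^{-1}$$
are bounded in $C^\infty$, and the derivative of the first and the value of the second are bounded away from zero. So the derivatives of $F$ along and across $W^s_{w\eta}$ have bounded distortion. The same holds on unstable curves, and the two families are uniformly transverse. Hence $s_k$ and $u_0$ change by bounded factors when we change $\xi$ and then $\eta$. This gives (M2), if $\lambda^s_w\asymp s_k$ and $\lambda^u_w\asymp u_0$ are defined as the suprema of the contraction factors along $w$.

In the $n$-th chart, at the points of the stable axis that come from the model, we have $\alpha=T_n\dd x$. Equation \eqref{eq:inv} reads $A_n(0,y_n)T_{n+1}=T_n-y_nE_n(0,y_n)$. By the distortion bounds,
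$$T_k=u_0\,l(y_0)\,T_0+\sum_{n<k}u_n\,G_n(s_n\zeta),\qquad\zeta=y_k/s_k,$$
where $l$ and the $G_n$ are bounded in $C^\infty$ and $|l|\ge c$. Replace each $G_n$ by its Taylor polynomial of degree $N_0$. As a function of $\zeta$, the remainder of the $n$-th term is $O(u_ns_n^{N_0+1})$ in every $C^i$, and $u_n\le C^nu_0$. For large $N_0$ the remainders add up to $O(u_0)$. This is (M4).

For (M3), take a second future $w\eta'$. The orbit of $p(\xi,w\eta')$ lies on the unstable axis at time $k$, hence at all earlier times. The other points of the lift of $W^s_{w\eta'}$ follow this orbit at a distance $O(e^{-\chi n/2})$ in our charts, with a small constant because $D$ is small. So the orbit $(x_n,y_n)$ of any point of $W^s_{w\eta'}$ stays in the charts for $0\le n\le k$, and $\sum(|x_n|+|y_n|)\le C$. By \eqref{eq:chart}, $|x_0|\asymp u_0|x_k|\le C\lambda^u_w$, which is the first bound.

Next take two points of that lift, and consider the difference of their heights above the $n$-th chart. It is $O(e^{-\chi n/2})$. By \eqref{eq:chart} it changes by $O(e^{-\chi(k-n)})$ at step $n$. Taking $n=\lfloor k/2\rfloor$, we see that it is $O(e^{-ck})$ at time $0$. The lift of $W^s_{w\eta}$ has constant height, so the second bound follows.

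The construction is symmetric in time, so (1) is proved.

For (2), recall that $\Lambda$ is conjugate to a suspension of an irreducible subshift of finite type \cite{Bow72}, and that $\mu_0$ is the suspension of a Gibbs measure. Here $K$ is bounded on all of $\Lambda$, so no cuts are needed. We apply Steps 3 and 4 to a small cylinder around a sequence that codes the given orbit. The recurrent sequences are dense in this cylinder.
\end{proof}

\subsection{Non-concentration}

\begin{Lemma}\label{Lem:NC}
Every model has the following properties, and their time reversals.
\begin{enumerate}
\item[(1)] For every $N$ there are $c>0$ and words $u_0,\dots,u_N$ with the same number of letters such that $|y(\xi u_iv,\eta)-y(\xi'u_jv,\eta)|\ge c\lambda^s_v$ for $i\ne j$ and all $v,\xi,\xi',\eta$.
\item[(2)] For every past $\xi$, word $w$ and interval $J$,
$$\nu^+\{\eta\in[w]^+:x(\xi,\eta)\in J\}\le C\,(|J|/\lambda^u_w)^c\,\nu[w].$$
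\end{enumerate}
\end{Lemma}

\begin{proof}
By (M2) and the Gibbs property we may take $v$ and $w$ empty. For (1), choose $N+1$ pasts with disjoint unstable curves. Let the $u_i$ be long terminal words of these pasts, and apply the time reversal of (M3).

For (2), let $u_0,u_1$ be given by the time reversal of (1), with $n_0$ letters each. If $\lambda^u_{w'}>C|J|$, then $x(\xi,\cdot)$ avoids $J$ on one of the sets $[w'u_0]^+$, $[w'u_1]^+$. So the futures with $x(\xi,\eta)\in J$, all of whose initial words $w'$ of at most $nn_0$ letters satisfy $\lambda^u_{w'}>C|J|$, have measure at most $(1-c)^n$. Let $n$ be a small multiple of $\log(1/|J|)$. By (M2) and \eqref{eq:moment}, the futures that fail the condition on initial words have measure $O(|J|^c)$.
\end{proof}

\section{An uncertainty principle on Gibbs shifts}\label{SEC:FUP}

In this section we fix a Gibbs shift and a word $w_*$, called the \textit{marker}. A \textit{block} is a word in which $w_*$ occurs exactly once, at the beginning. Reading from right to left, almost every past is in a unique way a concatenation of blocks. There are infinitely many blocks, and their durations have an exponential tail. A \textit{node} is a non-empty finite concatenation of blocks.

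For a real function $f$ on pasts, let $\|f\|_v$ be its oscillation on $[v]^-$. Let $\EE_v$ be the average over $[v]^-$ with respect to $\nu^-$.

\begin{Definition}
A finite-dimensional space $\cV$ of bounded continuous real functions on pasts is \emph{regular} if there are $C_0\ge1$, $\theta<1$ and a finite set of blocks $\cB_0$ such that for all $f\in\cV$ and all nodes $u,v$:
\begin{enumerate}
\item[(R1)] $e^{-C_0\ell(u)}\|f\|_v\le\|f\|_{uv}\le C_0\theta^{|u|}\|f\|_v$;
\item[(R2)] the oscillation of $f$ on $\{\xi v:\xi\text{ is a concatenation of blocks of }\cB_0\}$ is at least $\|f\|_v/C_0$.
\end{enumerate}
\end{Definition}

\begin{Theorem}\label{Thm:FUP}
Let $\cV$ be regular, $v$ a node, $\kappa>0$ and $b\ge2$. Let $\eta\mapsto f_\eta\in\cV$ be a measurable map on a probability space $(Y,\mathbb P)$. Suppose that $\|f_\eta-f_{\eta'}\|_v\le b$ for all $\eta,\eta'$, and that for all $\eta$,
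$$\mathbb P\{\eta':\|f_\eta-f_{\eta'}\|_v\le2\}\le b^{-\kappa}.$$
Then every measurable function $V$ with $|V|\le1$ satisfies
$$\EE_v\left|\int_Ye^{if_\eta(\xi)}V(\eta)\dd\mathbb P(\eta)\right|\le Cb^{-c}.$$
The constants depend only on the Gibbs shift, $w_*$, $C_0$, $\theta$, $\cB_0$, $\kappa$ and $d=\dim\cV$.
\end{Theorem}

\begin{proof}
\textit{Step 1: representations and their energy.}
Partition $Y$ into finitely many sets on which $f_\eta$ varies by at most $1/b$ for $\|\cdot\|_v$. Discard the null sets, let $M_j$ be the masses of the others, and choose a value $f_j$ on each. Up to $O(1/b)$, the integral equals
\begin{equation}\label{eq:rep}
G=\sum_jM_j\,a_j\,e^{if_j}
\end{equation}
with constants $|a_j|\le1$. The function $G$ and the phases $f_j$ are now fixed. We shall change the weights $M_j$ and the $a_j$ as we pass to deeper nodes.

Fix $u_0\in\cB_0$ and put
$$c_0=e^{-C_0\ell(u_0)}/(2C_0),\qquad\varepsilon_0=c_0/20,\qquad\gamma=(c_0/100)^2 .$$
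For any node $v$, define on $[v]^-$ the pseudo-distance
$$d_v(\xi,\xi')=\sup\{|f(\xi)-f(\xi')|:f\in\cV,\ \|f\|_v\le1\}\le1 .$$
An \textit{amplitude} on $v$ is a complex function on $[v]^-$ of modulus at most $1$ that is $\varepsilon_0$-Lipschitz for $d_v$. Amplitudes form a convex set. If $\|\cdot\|_{uv}\le t\|\cdot\|_v$ on $\cV$, then $d_v\le t\,d_{uv}$ on $[uv]^-$. In particular amplitudes restrict to amplitudes.

A \textit{representation} on $v$ is an identity \eqref{eq:rep} on $[v]^-$ with positive weights $M_j$ and amplitudes $a_j$. For $s\in(0,1/2]$, its \textit{energy} is
$$Z=\sum_jM_j\,m_j(1)^s,\qquad\text{where}\quad m_j(t)=\sum_{k:\ \|f_k-f_j\|_v\le t}M_k .$$

\begin{Claim}
For each $\varepsilon>0$ there is $s$ with the following property. Given a representation with energy $Z$ on a node $v$, one can partition $[v]^-$, modulo a null set, by nodes $v'$ with $\|\cdot\|_{v'}\le\frac12\|\cdot\|_v$, and find representations on them whose energies satisfy $\EE_vZ'\le(1+\varepsilon s)Z$.
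\end{Claim}

Apply the Claim $\lceil\log_2b\rceil$ times with $\varepsilon=\kappa/4$. At the start $Z\le b^{-\kappa s}$. At the end all the $f_j$ are within distance $1$ of each other, so the energy is $(\sum M_j)^{1+s}\ge|G|^{1+s}$. Hence $\EE_v|G|^{1+s}\le Cb^{-\kappa s/2}$, and the theorem follows. It remains to prove the Claim.

\medskip\noindent\textit{Step 2: a covering inequality.}
Let $\langle\cdot\rangle$ be the average over $j$ with weights $M_jm_j(1)^s/Z$, and put $\rho_j(t)=m_j(t)/m_j(1)$. We show that
\begin{equation}\label{eq:cover}
\langle\rho(t)\rangle\le Ct^d,\qquad\forall t\ge1,
\end{equation}
where $C\ge1$ depends only on $d$. A maximal $\frac12$-separated set gives a partition of $\cV$ into cells of diameter at most $1$, each of which is within distance $t$ of at most $Ct^d$ cells. Let $n_Q$ be the total weight in the cell $Q$. Then $m_j(1)\ge n_Q$ when $f_j\in Q$. Summing over pairs of cells within distance $t$, we get
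$$\sum_jM_j\,m_j(1)^{s-1}m_j(t)\le\sum_{Q,Q'}n_Q^s\,n_{Q'}\le\sum_{Q,Q'}\big(n_Q^{1+s}+n_{Q'}^{1+s}\big)\le Ct^dZ .$$

\medskip\noindent\textit{Step 3: the partition.}
Fix $n_1$ with $C_0\theta^{n_1}\le1/2$, and let $n_2\ge n_1$. Read $n_1$ blocks to the left of $v$. Go on reading as long as all the blocks read belong to $\cB_0$ and there are fewer than $n_2$ of them. Let $u$ be the word read, and $v'=uv$. Call $v'$ \textit{special} if $u$ consists of $n_2$ blocks of $\cB_0$.

Put $\Gamma=e^{C_0\ell(u)}$, so that $\|\cdot\|_v\le\Gamma\|\cdot\|_{v'}$. Each new block lies outside $\cB_0$ with conditional probability bounded below. So $\ell(u)$ has an exponential tail, uniformly in $v$ \textit{and in $n_2$}. For $x\ge1$ and $s\le s_1$ we have $x^s-1\le(s/s_1)x^{s_1}$. We can therefore fix a small $s_1$ and then a large $R\ge2$, both independent of $n_2$, such that
\begin{equation}\label{eq:tail}
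\EE_v\big[\big((C\Gamma^d)^s-1\big)1_{\Gamma>R}\big]\le\varepsilon s/2,\qquad\forall s\le s_1 .
\end{equation}
Now fix $n_2$ with $C_0\theta^{n_2}R\le\gamma$. Every special node has conditional probability at least some $c_R>0$.

\medskip\noindent\textit{Step 4: cancellation.}
Suppose that $f=f_k-f_j$ satisfies $1<\|f\|_v\le R$. Let $v_1$ be the first of the nodes $u_0^nv$ with $\|f\|_{v_1}\le1$. By (R1) and (R2) applied to $v_1$, there are two pasts $\xi,\xi'$, each in a special node, with $c_0\le|f(\xi)-f(\xi')|\le1$.

Let $A=(a_j+a_ke^{if})/2$. Then $|A|\le1-2\gamma$ at one of these two pasts. Otherwise, at both we would have $|a_k|\ge1/2$ and, by the parallelogram law, $|a_j-a_ke^{if}|\le4\sqrt\gamma$. Subtracting would give
$$c_0/4\le\tfrac12|e^{if(\xi)}-e^{if(\xi')}|\le8\sqrt\gamma+2\varepsilon_0,$$
which is false. Assign to the ordered pair $(j,k)$ the special node $v'$ that contains such a past.

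Both $A$ and $A'=Ae^{-if}$ are $R$-Lipschitz for $d_v$, hence $\gamma$-Lipschitz for $d_{v'}$. So $A/(1-\gamma)$ and $A'/(1-\gamma)$ are amplitudes on $v'$. Moreover,
\begin{equation}\label{eq:swap}
a_je^{if_j}+a_ke^{if_k}=Ae^{if_j}+A'e^{if_k}.
\end{equation}
Give the pair $(j,k)$ the weight $w_{jk}=M_jM_k/(2m_j(2R))$. Then $\sum_kw_{jk}\le M_j/2$. Since $m_j(2R)\ge m_k(R)$, we also have $\sum_jw_{jk}\le M_k/2$. So all the pairs can draw their weights from \eqref{eq:rep} at the same time.

On each special node, apply \eqref{eq:swap} with weight $w_{jk}$ to every pair assigned to it, and collect the terms with the same phase. On the other nodes, just restrict the representation. By convexity we obtain representations with weights $M_j'\in[(1-\gamma)M_j,M_j]$, and
\begin{equation}\label{eq:gain}
\EE_v\Big(1-\frac{M'_j}{M_j}\Big)\ge\frac{c_R\gamma}{M_j}\sum_kw_{jk}=\frac{c_R\gamma}{2}\cdot\frac{\rho_j(R)-1}{\rho_j(2R)} .
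\end{equation}

\medskip\noindent\textit{Step 5: the new energy.}
A unit ball for $v'$ lies in a ball of radius $\Gamma$ for $v$. Since $M'_j\le M_j$ and $\rho_j(\Gamma)\ge1$,
$$Z'/Z\le\langle\rho(\Gamma)^s\rangle-\langle1-M'/M\rangle .$$
If $\Gamma\le R$, the first term is at most $\langle\rho(R)^s\rangle$. In all cases it is at most $(C\Gamma^d)^s$, by \eqref{eq:cover} and Jensen's inequality.

Put $S=\langle(\rho(R)-1)/\rho(2R)\rangle$. We have $x^s-1\le2s\sqrt{x-1}$ for $x\ge1$. The Cauchy-Schwarz inequality and \eqref{eq:cover} then give
$$\langle\rho(R)^s\rangle\le1+2s\sqrt S\,\langle\rho(2R)\rangle^{1/2}\le1+CsR^{d/2}\sqrt S .$$
Together with \eqref{eq:tail} and \eqref{eq:gain}, this yields
$$\EE_vZ'/Z\le1+\varepsilon s/2+CsR^{d/2}\sqrt S-c_R\gamma S/2\le1+\varepsilon s/2+C_Rs^2 .$$
The Claim follows by taking $s$ small.
\end{proof}

\section{Proof of Theorem \ref{Thm:A}}\label{SEC:A}

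In the first three subsections we work with an arbitrary model.

\subsection{Smooth and non-smooth templates}

The model is \textit{$s$-smooth} if there are functions $T_\eta$ on $I$, bounded in $C^\infty$, such that $T(\xi,\eta)=T_\eta(y(\xi,\eta))$ for all $\xi,\eta$. It is \textit{$u$-smooth} if its time reversal is $s$-smooth.

\begin{Lemma}\label{Lem:spread}
Suppose that, for one future $\eta$ and one function $\hat T\in C^\infty(I)$, we have $T(\xi,\eta)=\hat T(y(\xi,\eta))$ on a set $E$ of pasts of positive measure. Then the model is $s$-smooth.
\end{Lemma}

\begin{proof}
Choose a density point of $E$ in which every word occurs infinitely often. Let $v_n$ be its terminal word with $n$ letters, and $E_n=\{\xi:\xi v_n\in E\}$. Then $\nu^-(E_n)\to1$.

Apply (M4) to $v_n$, and expand $\hat T({\rm const}+\lambda^s_{v_n}\zeta)$ to order $N_0$ in $\zeta$. The remainder is $O(\lambda^u_{v_n})$ in every $C^i$. So for $\xi\in E_n$,
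$$T(\xi,v_n\eta)=\frac{P_n(\zeta_n(y))+h_n(y)}{l_n(y)},\qquad y=y(\xi,v_n\eta),$$
where $\deg P_n\le N_0$ and the $h_n$ are bounded in $C^\infty$. For large $n$, Lemma \ref{Lem:NC}(1) gives $N_0+1$ points of $E_n$ with uniformly separated values of $y$. Since $T$ is bounded, Lagrange interpolation shows that the $P_n$ are bounded. So the right-hand sides are bounded in $C^\infty$.

Every future is a limit of a subsequence of $v_n\eta$, and every cylinder meets $E_n$ for large $n$. We conclude by compactness and the continuity of $T$ and $y$.
\end{proof}

\begin{Lemma}\label{Lem:regular}
Let $N\ge N_0$. For a future $\eta$, let $\cV_\eta$ be the space of functions
$$f(\xi)=P(y(\xi,\eta))+t\,T(\xi,\eta),\qquad\deg P\le N,$$
where $t\in\RR$ if the model is not $s$-smooth, and $t=0$ if it is. There is a marker for which all the spaces $\cV_\eta$ are regular with the same $C_0,\theta,\cB_0$. Moreover $\|f\|_v\ge c|t|\lambda^u_v$ for every node $v$.
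\end{Lemma}

\begin{proof}
By (M2) and (M4), for every word $v$,
\begin{equation}\label{eq:zoom}
f(\xi v)={\rm const}+P_v(\zeta(y))+t_v\big(h(y)+l(y)T(\xi,\eta')\big),\qquad\eta'=v\eta,\quad y=y(\xi,\eta').
\end{equation}
Here $t_v=t\lambda^u_v$, $\deg P_v\le N$ and $P_v(0)=0$. The triple $(\zeta,h,l)$ lies in a compact set $\mathcal K$ of smooth functions with $|\zeta'|,|l|\ge c$. Put $|f|_v=|P_v|+|t_v|$, for any fixed norm on polynomials. Since $y$ and $T$ are H\"older, $\|f\|_{uv}\le C\theta^{|u|}|f|_v$ for every word $u$, including the empty one.

Fix any future $\eta_*$. Consider the right-hand side of \eqref{eq:zoom} with $\eta'=\eta_*$, $|P_v|+|t_v|=1$ and $(\zeta,h,l)\in\mathcal K$. It is never constant in $\xi$. If $t_v\neq0$ this follows from Lemma \ref{Lem:spread}, and if $t_v=0$ it holds because $y$ takes infinitely many values. By compactness, there is a finite set $E$ of pasts on which all these functions have oscillation at least $2c$.

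For large $n$, the oscillation stays at least $c$ if we change $\eta'$ and the points of $E$ outside their $n$ letters nearest to the origin. Take the first $n$ letters of $\eta_*$ as the marker $w_*$. In each point of $E$, replace everything before the last $n$ letters by $\cdots w_*w_*$. These pasts involve only a finite set $\cB_0$ of blocks. Every node $v$ begins with $w_*$, so the oscillation of $f$ on $Ev$ is at least $c|f|_v$. Thus $\|f\|_v\asymp|f|_v$ for all nodes. This gives (R2), the upper bound in (R1), and the last assertion.

For the lower bound in (R1), let $u,v$ be nodes. Then
$$|t_v|\le e^{C\ell(u)}|t_{uv}|\le e^{C\ell(u)}\|f\|_{uv}.$$
By \eqref{eq:zoom}, the oscillation of $P_v(\zeta(y))$ for $\xi\in[u]^-$ obeys the same bound. By Lemma \ref{Lem:NC}(1), $[u]^-$ contains $N+1$ pasts whose values of $\zeta(y)$ are $e^{-C\ell(u)}$-separated. Lagrange interpolation gives $|P_v|\le e^{C\ell(u)}\|f\|_{uv}$.
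\end{proof}

Suppose now that the model is both $s$-smooth and $u$-smooth. By \eqref{eq:alpha}, $\alpha$ extends to covector fields $\alpha^s_\eta(y)$ along $W^s_\eta$ and $\alpha^u_\xi(x)$ along $W^u_\xi$, bounded in $C^\infty$. Their integrals along these curves are the increments of $\psi^s_\eta$ and $\psi^u_\xi$. At $p=p(\xi,\eta)$, define a linear map $D\alpha_p$ from vectors to covectors, and a number $\Omega$, by
$$D\alpha_p(e^s)=(\alpha^s_\eta)',\qquad D\alpha_p(e^u)=(\alpha^u_\xi)',\qquad\Omega(\xi,\eta)=D\alpha_p(e^u)(e^s)-D\alpha_p(e^s)(e^u).$$
By Lemma \ref{Lem:NC}(1), $p$ is accumulated along both curves by other points of the model. The derivatives above differ from the corresponding difference quotients of $\alpha$ by at most $C$ times the distance. So they do not depend on the extensions, and $\Omega$ is continuous.

Differentiate \eqref{eq:inv} along both curves and antisymmetrize. The second derivatives of $F$ and $\tau$ cancel, and we get
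\begin{equation}\label{eq:Omega}
|\Omega(\xi,w\eta)|\asymp|\Omega(\xi w,\eta)|\,\lambda^s_w/\lambda^u_w .
\end{equation}

\begin{Definition}
A model is \emph{integrable} if it is $s$-smooth and $u$-smooth, and $\Omega\equiv0$.
\end{Definition}

\subsection{Oscillation of the phase}

\begin{Proposition}\label{Prop:key}
If the model is not integrable, there are $C,c>0$ such that for all $|b|\ge1$ and all measurable $U,V$ of modulus at most $1$,
$$\left|\int e^{ib\Phi(\xi,\eta)}\,U(\xi)V(\eta)\dd\nu\right|\le C|b|^{-c}.$$
\end{Proposition}

\begin{proof}
We may assume that $b$ is large and positive. Call a quantity \textit{negligible} if it is $O(b^{-c})$ for some $c>0$.

We cut $\cA^\ZZ$ into rectangles $[v]^-\times[w]^+$ by stopping rules. Fix $\kappa,\varepsilon>0$, let $\delta\in[b^{-1},b^{-\kappa}]$, and let $w$ be the shortest initial word of $\eta$ with $\lambda^u_w\le\delta$. It has $O(\log b)$ letters. By the exponential tail and \eqref{eq:moment}, outside a set of negligible measure, uniformly in $\delta$, we have
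\begin{equation}\label{eq:stop}
\lambda^u_w\ge\delta b^{-\varepsilon}\qquad\text{and}\qquad|w|\ge c\log b .
\end{equation}
The same holds for the shortest terminal node $v$ of $\xi$ with $\lambda^s_v\le\delta$. On a rectangle made of such words, $\varrho$ is constant up to a negligible error. So we may integrate there against $\nu^-\times\nu^+$.

We shall discard rectangles of negligible total measure. In each remaining rectangle we shall find a point $(\xi_0,\eta_0)$ and functions $f_\eta\in\cV_{\eta_0}$ such that, for a fixed $\kappa'>0$,
\begin{gather}
b\,\Phi(\xi,\eta)-b\,\Phi(\xi,\eta_0)-f_\eta(\xi)\quad\text{is negligible},\label{eq:goal1}\\
\|f_\eta-f_{\eta'}\|_v\ge c\,b^{\kappa'}\,|x(\xi_0,\eta)-x(\xi_0,\eta')|/\lambda^u_w .\label{eq:goal2}
\end{gather}
This is enough. Indeed, \eqref{eq:goal1} gives $\|f_\eta-f_{\eta'}\|_v\le Cb$. By \eqref{eq:goal2} and Lemma \ref{Lem:NC}(2), balls of radius $2$ have negligible probability in $[w]^+$. So Theorem \ref{Thm:FUP}, applied with $Cb$ in place of $b$, shows that the average of the integrand over the rectangle is negligible, uniformly. We write $p_0=(x_0,y_0)=p(\xi_0,\eta_0)$.

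\medskip\noindent\textit{Case 1: the model is not $s$-smooth.}
Choose $\kappa>0$ with $(2N_0+1)\kappa\le c_1/4$, then $N\ge N_0+2/\kappa$, and then the marker of Lemma \ref{Lem:regular}. Let $v$ be the shortest node with $\lambda^s_v\le b^{-\kappa}$. We may assume $\lambda^s_v\ge b^{-2\kappa}$, so that $\lambda^u_v\ge b^{-2N_0\kappa}$. Put
$$\delta=b^{-1+\kappa/4}/\lambda^u_v\in[b^{-1},b^{-1+c_1/4}].$$
Then $b\delta^{1+c_1}\le b^{-c_1/2}$. Let $w$ be the shortest word with $\lambda^u_w\le\delta$. We may assume $\lambda^u_w\ge\delta b^{-\kappa/8}$. Choose any $(\xi_0,\eta_0)$ in the rectangle.

For $\eta\in[w]^+$, put $G=g^s_\eta-g^s_{\eta_0}$ and $H=\psi^s_\eta-\psi^s_{\eta_0}$. For $\xi\in[v]^-$, write $y=y(\xi,\eta_0)$, $T=T(\xi,\eta_0)$, and $(\dot x,\dot y)=p(\xi,\eta)-p(\xi,\eta_0)$. This vector is $O(\delta)$ by (M3). By Taylor's formula, \eqref{eq:C1} and \eqref{eq:alpha}, the following three equalities hold up to $O(\delta^{1+c_1})$:
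\begin{align*}
\dot x-(g^s_{\eta_0})'(y)\,\dot y&=G(y),\\
\psi^s_\eta(y+\dot y)-\psi^s_{\eta_0}(y)&=H(y)+(\psi^s_{\eta_0})'(y)\,\dot y,\\
\psi^u_\xi(x(\xi,\eta))-\psi^u_\xi(x(\xi,\eta_0))&=(\psi^s_{\eta_0})'(y)\,\dot y+T\cdot\big(\dot x-(g^s_{\eta_0})'(y)\,\dot y\big).
\end{align*}
Hence
\begin{equation}\label{eq:expansion}
\Phi(\xi,\eta)-\Phi(\xi,\eta_0)=H(y)-G(y)\,T+O(\delta^{1+c_1}).
\end{equation}
For $\xi=\xi_0$, the first equality also gives
$$G(y_0)=j\cdot(x(\xi_0,\eta)-x_0)+O(\delta^{1+c_1}),\qquad j=1-(g^s_{\eta_0})'(y_0)\,(g^u_{\xi_0})'(x_0)\ge1/2 .$$

On $[v]^-$ we have $|y-y_0|\le C\lambda^s_v$. By (M4), $T=P(y)+O(\lambda^u_v)$ there, for a polynomial $P$ of degree at most $N_0$. In particular $P(y)$ is bounded on $[v]^-$. By \eqref{eq:C1} with $\varepsilon=\kappa/4$,
$$G(y)\,T=G(y)P(y)+G(y_0)\big(T-P(y)\big)+O\big(\delta^{1-\kappa/4}\lambda^s_v\lambda^u_v\big).$$
The last error, multiplied by $b$, is $O(b^{-\kappa/2})$. In $H(y)-G(y)P(y)$, replace $H$ and $G$ by their Taylor polynomials of degree $N-N_0$ at $y_0$. This costs $O(b^{-2})$. So \eqref{eq:goal1} holds with
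$$f_\eta=P_\eta(y)-b\,j\,(x(\xi_0,\eta)-x_0)\,T,\qquad\deg P_\eta\le N .$$
We need no information about $P_\eta$. The last assertion of Lemma \ref{Lem:regular} gives \eqref{eq:goal2}, because $b\lambda^u_v\lambda^u_w\ge b^{\kappa/8}$.

If the model is not $u$-smooth, we apply Case 1 to its time reversal.

\medskip\noindent\textit{Case 2: the model is $s$-smooth and $u$-smooth, and $\Omega\not\equiv0$.}
Take the marker of Lemma \ref{Lem:regular} for $N=N_0$, and put $\delta=b^{-9/20}$. Let $v$ and $w$ be the shortest node and the shortest word with $\lambda^s_v\le\delta$ and $\lambda^u_w\le\delta$. By \eqref{eq:stop} we may assume that $\lambda^s_v,\lambda^u_w\ge\delta b^{-1/40}$. We may also assume that $v$ ends with a word $v_1$, and $w$ begins with a word $w_1$, such that $\lambda^s_{v_1},\lambda^u_{w_1}\in[\delta^{2/3},\delta^{1/3}]$.

There is a cylinder on which $|\Omega|\ge c$. For any $\varepsilon>0$, outside a set of negligible measure, the orbit enters it within duration $\varepsilon\log b$. By \eqref{eq:Omega}, we may therefore assume that the rectangle contains a point with $|\Omega(\xi_0,\eta_0)|\ge b^{-1/40}$.

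Consider the affine form $\alpha_1(z)=\alpha_{p_0}+D\alpha_{p_0}(z-p_0)$, and let $\eta\in[w]^+$. The function $\alpha^s_\eta-\alpha^s_{\eta_0}$ of $y$ is bounded in $C^2$. It is $O(\delta)$ at every point $y(\xi,\eta_0)$, because the $\alpha^u_\xi$ are uniformly Lipschitz. By Lemma \ref{Lem:NC}(1), two such points lie within $C\lambda^s_{v_1}$ of $y_0$ and at least $c\lambda^s_{v_1}$ apart. So the derivative of this function is $O(\delta^{1/3})$ for $|y-y_0|\le C\delta$. By \eqref{eq:C1}, the slopes of the two curves also differ by $O(\delta^{1/3})$. At the point $p(\xi_0,\eta)$ we have $\alpha^s_\eta=\alpha^u_{\xi_0}=\alpha_1+O(\delta^2)$. Therefore $\alpha^s_\eta=\alpha_1+O(\delta^{4/3})$ on the part of $W^s_\eta$ within $C\delta$ of $p_0$. The same holds for $\alpha^u_\xi$ with $\xi\in[v]^-$.

The quadrilateral with opposite corners $p_0$ and $p(\xi,\eta)$ has sides of length $O(\delta)$. They lie within $O(\delta^{4/3})$ of those of the parallelogram spanned at $p_0$ by $(x(\xi_0,\eta)-x_0)e^u$ and $(y(\xi,\eta_0)-y_0)e^s$. Stokes' formula for $\alpha_1$ gives
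$$\Delta(p_0,p(\xi,\eta))=\Omega(\xi_0,\eta_0)\,(x(\xi_0,\eta)-x_0)\,(y(\xi,\eta_0)-y_0)+O(\delta^{7/3}).$$
We have $b\delta^{7/3}=b^{-1/20}$. By \eqref{eq:Delta}, \eqref{eq:goal1} holds with $f_\eta$ affine in $y(\xi,\eta_0)$, of slope $b\,\Omega(\xi_0,\eta_0)(x(\xi_0,\eta)-x_0)$. Since $\|y\|_v\ge c\lambda^s_v$ and $b\,|\Omega(\xi_0,\eta_0)|\,\lambda^s_v\lambda^u_w\ge b^{1/40}$, we also have \eqref{eq:goal2}.
\end{proof}

\subsection{Decay of correlations}

\begin{Proposition}\label{Prop:mixing}
The measure $\mu$ of a model that is not integrable is exponentially mixing.
\end{Proposition}

\begin{proof}
We follow the Laplace transform scheme of \cite{Pol85,Dol98}. Fix $\beta$. Give the futures the distance $\theta^n$, where $n$ is the number of common initial letters. We take $\theta<1$ so close to $1$ that all the H\"older functions below are Lipschitz, and we write $|u|_\theta$ for the Lipschitz constant. With $\nu_\eta=\varrho(\cdot,\eta)\nu^-$, put
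$$\cL_zu(\eta)=\sum_{a\in\cA}\nu_\eta([a]^-)\,e^{-zr(a\eta)}\,u(a\eta).$$
By (M5) and the exponential tail, this is a holomorphic family of operators on bounded Lipschitz functions for ${\rm Re}\,z>-2\delta_0$, for some $\delta_0\in(0,1)$. We use three standard facts about Gibbs-Markov maps \cite{AD01}.
\begin{itemize}
\item The operator $\cL_0$ has a spectral gap.
\item For real $b$, $\|\cL_{ib}^nu\|_\infty\le\|u\|_\infty$ and $|\cL^n_{ib}u|_\theta\le C(1+|b|)\|u\|_\infty+\theta^n|u|_\theta$.
\item If $1$ is in the spectrum of $\cL_{ib}$, then $e^{-ibr}=u\circ\sigma/u$ for a Lipschitz function $u$ of modulus one.
\end{itemize}

\noindent\textit{Step 1: the imaginary axis.}
For large $|b|$, let $\|u\|_b=\|u\|_\infty+|u|_\theta/|b|$ and $n=\lceil C_1\log|b|\rceil$, with $C_1$ large. Let $\|u\|_b\le1$ and $|V|\le1$. Write each past as $\xi v$ with $|v|=n$. Then
$$\int V\cdot\cL_{ib}^nu\dd\nu^+=\int V(\eta)\,e^{-ibr_n(v\eta)}\,u(v\eta)\dd\nu(\xi v,\eta).$$
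Up to $O(|b|\theta^n)$, both $u(v\eta)$ and $b\Phi(\xi,v\eta)$ are independent of $\eta$. By \eqref{eq:roof}, the integral is then of the form treated in Proposition \ref{Prop:key}. So $\|\cL^n_{ib}u\|_{L^1}\le C|b|^{-c}$. By the spectral gap,
$$\|\cL_{ib}^{2n}u\|_\infty\le\big\|\cL_0^n|\cL^n_{ib}u|\big\|_\infty\le C|b|^{-c}.$$
The second fact now gives $\|\cL_{ib}^{3n}\|_b\le C|b|^{-c}$. With the same $n$ and the same norm, this bound holds for all $\cL_{ib'}$ with $|b'-b|\le1$.

\medskip\noindent\textit{Step 2: a strip.}
On the disc $|z-ib|\le\delta_0$ we have $\|\cL_z\|_b\le C$. So the subharmonic function $\log\|\cL_z^{3n}\|_b$ is at most $C\log|b|$ on this disc, and at most $-c\log|b|$ on its vertical diameter. Apply the two-constants theorem to each half-disc. We get $\delta>0$, independent of $b$, such that $\|\cL^{3n}_{a+ib}\|_b\le1/2$ for $|a|\le\delta$ and $|b|$ large. Hence $\|(1-\cL_{a+ib})^{-1}\|\le|b|^C$ there.

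If $1$ were in the spectrum of $\cL_{ib}$ for some $b\ne0$, the third fact would give $\cL_{ikb}u^k=u^k$ for all $k$. This contradicts Step 1. At $z=0$ the leading eigenvalue has derivative $-\bar r$, where $\bar r=\int r\dd\nu^+>0$. After reducing $\delta$, the operator $(1-\cL_z)^{-1}$ is therefore meromorphic on $|{\rm Re}\,z|\le\delta$, grows polynomially, and has only a simple pole at $0$.

\medskip\noindent\textit{Step 3: correlations.}
Let $\|V_1\|_\beta,\|V_2\|_\beta\le1$ and $\mathcal C(t)=\int V_1\cdot V_2\circ\varphi^t\dd\mu$. This function is uniformly $\beta$-H\"older in $t$. Fix a past $\xi_0$ and a time $t_0>0$. On the one-sided suspension with roof $r$, put
$$v_j(\eta,s)=V_j\big(\varphi^{t_0+s}q(\xi_0,\eta)\big),\qquad j=1,2 .$$
By (M1), changing $\xi_0$ changes $v_j$ by $O(e^{-ct_0})$. So the correlation function $\mathcal C_0$ of $v_1,v_2$ under the semiflow satisfies $|\mathcal C-\mathcal C_0|\le Ce^{-ct_0}$. The means of $v_j$ and $V_j$ differ by the same amount.

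Suppose that $\eta,\eta'$ share $k\ge1$ initial letters. Up to a time shift $O(e^{-ck})$, the points $q(\xi_0,\eta)$ and $q(\xi_0,\eta')$ lie on one strong unstable curve. After one return they are $O(e^{-ck})$ apart, and hence also at all earlier times. So $v_1(\cdot,s)$ has Lipschitz constant at most $Ce^{Ct_0}$ on each $[a]^+$.

Put $v_{j,z}(\eta)=\int_0^{r(\eta)}e^{zs}v_j(\eta,s)\dd s$. Splitting according to the number of returns gives, for $0<{\rm Re}\,z\le\delta$,
$$\int_0^\infty e^{-zt}\,\mathcal C_0(t)\dd t=H(z)+\frac1{\bar r}\int v_{2,-z}\cdot(1-\cL_z)^{-1}\cL_zv_{1,z}\dd\nu^+ .$$
The term $H$ accounts for orbit segments without a return. If $\delta$ is small, the exponential tail shows that on the strip $H$ is bounded and holomorphic, $v_{2,-z}$ is bounded in $L^1$, and $\cL_zv_{1,z}$ has Lipschitz norm at most $C(1+|z|)e^{Ct_0}$. So the Laplace transform extends meromorphically to the strip. Its residue at $0$ is the product of the means of $v_1$ and $v_2$.

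Convolve $\mathcal C_0$ with a smooth bump of mass one, rescaled to be supported in $[0,e^{-t_0}]$. On the strip, the Laplace transform of the bump is $O((1+e^{-t_0}|z|)^{-k})$ for every $k$. We may thus move the inversion contour to ${\rm Re}\,z=-\delta$. Using the H\"older continuity of $\mathcal C$, we obtain for $t\ge1$
$$\Big|\mathcal C(t)-\int V_1\dd\mu\int V_2\dd\mu\Big|\le Ce^{-ct_0}+Ce^{Ct_0-\delta t}.$$
It remains to take $t_0$ equal to a small multiple of $t$.
\end{proof}

\subsection{Integrable models and flat horseshoes}

We use the version of Journ\'e's lemma proved by Nicol-T\"or\"ok \cite{NT07}, in the following form. \textit{Consider a function on a hyperbolic basic set of a smooth surface map. If its restrictions to the local stable and unstable leaves have extensions to these leaves that are bounded in $C^{k+1}$, then it is the restriction of a $C^k$ function.}

\begin{proof}[Proof of Theorem \ref{Thm:A}]
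Suppose that $\mu$ is not exponentially mixing. Let $\Lambda$ be a horseshoe homoclinically related to $\mu$, with measure of maximal entropy $\mu_0$. Take the model for $\mu$ given by Proposition \ref{Prop:model}(1), and call it the \textit{main model}. By Proposition \ref{Prop:mixing} it is integrable. We show that $\Lambda$ is flat.

\medskip\noindent\textit{Step 1: $\alpha$ is smooth on $\Lambda$.}
Consider any model for $\mu_0$ given by Proposition \ref{Prop:model}(2), and mark its data with a tilde. The orbit of almost every point $\tilde p(\omega)$ meets the set of points of the main model. Countably many local holonomies from $\tilde D$ to $D$ account for all such meetings. So one of them, say $F$, sends $\tilde p(\omega)$ to a point of the main model for all $\omega$ in a set $E$ of positive measure.

By Fubini's theorem, almost every $(\xi,\eta)\in E$ is a density point of both slices of $E$ through it. Fix such a point. By local uniqueness of stable manifolds, $F$ maps a neighborhood of $\tilde p(\xi,\eta)$ in $\tilde W^s_\eta$ into one stable curve of the main model. Along that curve, $\alpha$ is the restriction of a smooth field. The strong directions are intrinsic, so $\tilde\alpha=F^*\alpha+{\rm d}\tau$ on $\tilde p(E)$. Hence $\tilde T(\cdot,\eta)$ is a smooth function of $y$ on a set of positive measure. By Lemma \ref{Lem:spread} and its time reversal, the second model is $s$-smooth and $u$-smooth.

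By Lemma \ref{Lem:NC}(2), the points $\tilde p(\xi,\eta)$ just considered are accumulated along both curves by other points of $\tilde p(E)$. The computation that gave \eqref{eq:Omega} therefore applies to $F$, and shows that $\tilde\Omega=0$ almost everywhere on $E$. By \eqref{eq:Omega}, ergodicity and continuity, $\tilde\Omega\equiv0$.

The uniform smoothness along the curves passes to the closure of the set of points $\tilde p(\omega)$. Finitely many of these closures, flowed for a bounded time, cover $\Lambda$ with their interiors. Fix a cross-section of $\Lambda$ made of finitely many discs. It meets $\Lambda$ in a basic set $\Lambda_0$ of the Poincar\'e map. By the Nicol-T\"or\"ok theorem, for every $k\ge2$ the covector field $\alpha$ on $\Lambda_0$ is the restriction of a $C^k$ form $\hat\alpha$. Since $\tilde\Omega\equiv0$ in each model, ${\rm d}\hat\alpha$ vanishes on a dense subset of $\Lambda_0$, hence on $\Lambda_0$.

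\medskip\noindent\textit{Step 2: vanishing to infinite order.}
Every point of $\Lambda_0$ is accumulated by $\Lambda_0$ from two transverse directions. So if a $C^1$ function vanishes on $\Lambda_0$, then so does its differential. By induction, ${\rm d}\hat\alpha=O(d(\cdot,\Lambda_0)^{k-1})$.

Along a local stable curve of $\Lambda_0$, the function $\hat\alpha(e^s)-(\psi^s)'$ is bounded in $C^k$. It vanishes on the intersection with $\Lambda_0$, which is a perfect set. So it is $O(\delta^k)$ within distance $\delta$ of that set. The same holds along unstable curves.

Let $p,p'\in\Lambda_0$ be at distance $\delta$. By \eqref{eq:Delta}, $\Delta(p,p')$ is the integral of $\hat\alpha$ around a quadrilateral of diameter $O(\delta)$, up to an error $O(\delta^{k+1})$. By Stokes' formula it is $O(\delta^{k+1})$. The temporal distance does not change when we move the points along the flow to the section. Since $k$ is arbitrary, $\Lambda$ is flat.
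\end{proof}

\section{Periodic orbits and generic flows}\label{SEC:BC}

\subsection{The periodic orbit criterion}

\begin{proof}[Proof of Theorem \ref{Thm:B}]
By the Birkhoff-Smale theorem, $\cO$ and its homoclinic orbit lie in a horseshoe $\Lambda$, which is homoclinically related to $\mu$. By Theorem \ref{Thm:A}, it suffices to show that \eqref{eq:periods} fails if $\Lambda$ is flat.

Take the model constructed in Proposition \ref{Prop:model}(2) at a point of $\cO$. Fix a past $\xi_0$, and consider the roof
$$r'(\eta)=r(\eta)+\Phi(\xi_0,\eta)-\Phi(\xi_0,\sigma\eta),$$
which is cohomologous to $r$. By \eqref{eq:roof} and \eqref{eq:Delta}, every letter $a$ satisfies
$$r'(a\eta)-r'(a\eta')=\Delta\big(p(\xi_0a,\eta),\,p(\xi_0,\eta')\big).$$
Suppose that $\eta,\eta'$ share $2n$ initial letters. By \eqref{eq:roof}, shifting both sequences $n$ times does not change the right-hand side. It brings the two points within distance $Ce^{-cn}$ of each other. If $\Lambda$ is flat, the oscillation of $r'$ on cylinders with $n$ letters is therefore $O(e^{-kn})$ for every $k$.

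The orbit $\cO$ is coded by $a^\infty$ for some letter $a$. Up to a shift of the index $n$, the orbit $\cO_n$ is coded by $(a^nu)^\infty$ for a fixed word $u$. Each future on this orbit begins with a terminal word of $a^nu$, followed by $a^n$. Replacing what follows that terminal word by $a^\infty$, we get
$$\Per(\cO_n)=\sum_{j=1}^nr'(a^jua^\infty)+\sum_{0\le i<|u|}r'\big(\sigma^i(ua^\infty)\big)+O(ne^{-kn}).$$
Finally, $r'(a^{n+1}ua^\infty)=r'(a^\infty)+O(e^{-kn})$ and $r'(a^\infty)=\Per(\cO)$. Since $k$ is arbitrary, the upper limit in \eqref{eq:periods} is zero.
\end{proof}

\subsection{Open and dense exponential mixing}

\begin{Theorem}[\cite{LL26}]\label{Thm:good}
Let $\vartheta$ be a H\"older function on $M$. Among the $C^\infty$ vector fields with $\Var(\vartheta)<h_{\rm top}(X)$, there is an open and dense set $\mathcal U$ with the following property. For $X\in\mathcal U$, every ergodic equilibrium state of $\vartheta$ is homoclinically related to a hyperbolic periodic orbit $\cO$ with a transverse homoclinic orbit along which the periods have good asymptotics. In particular, for some $\kappa\in\RR$,
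$$\Per(\cO_n)=n\,\Per(\cO)+\kappa+e_n,\qquad e_n\to0,\qquad\limsup_{n\to\infty}|e_n|^{1/n}>0 .$$
\end{Theorem}

This is the property from which Li-Liu derive rapid mixing in \cite[Theorem E]{LL26}; see also Sections 1.6 and 1.8 of that paper. The expansion of the periods along a homoclinic orbit, whose remainder has a nonzero exponential leading term, is due to Field-Melbourne-T\"or\"ok \cite{FMT07}.

\begin{proof}[Proof of Theorem \ref{Thm:C} and Theorem \ref{Thm:MME}]
Let $X\in\mathcal U$ and let $\mu$ be an ergodic equilibrium state of $\vartheta$. Take $\cO$ and $e_n$ from Theorem \ref{Thm:good}. If \eqref{eq:periods} failed, then $e_{n+1}-e_n$ would be $O(e^{-kn})$ for every $k$. Since $e_n\to0$, the same would hold for $e_n$, which is a contradiction. So $\mu$ is exponentially mixing by Theorem \ref{Thm:B}. This proves Theorem \ref{Thm:C}, and the choice $\vartheta\equiv0$ gives Theorem \ref{Thm:MME}.
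\end{proof}

\begin{thebibliography}{99}

\bibitem{AD01} J. Aaronson and M. Denker, Local limit theorems for partial sums of stationary sequences generated by Gibbs-Markov maps, \textit{Stoch. Dyn.} 1 (2001).

\bibitem{AM16} V. Ara\'ujo and I. Melbourne, Exponential decay of correlations for nonuniformly hyperbolic flows with a $C^{1+\alpha}$ stable foliation, including the classical Lorenz attractor, \textit{Ann. Henri Poincar\'e} 17 (2016).

\bibitem{AGY06} A. Avila, S. Gou\"ezel and J.-C. Yoccoz, Exponential mixing for the Teichm\"uller flow, \textit{Publ. Math. IH\'ES} 104 (2006).

\bibitem{BLT23} A. Backus, J. Leng and Z. Tao, The fractal uncertainty principle via Dolgopyat's method in higher dimensions, arXiv:2302.11708.

\bibitem{BKS24} S. Baker, O. Khalil and T. Sahlsten, Fourier decay from $L^2$-flattening, arXiv:2407.16699.

\bibitem{BV05} V. Baladi and B. Vall\'ee, Exponential decay of correlations for surface semi-flows without finite Markov partitions, \textit{Proc. Amer. Math. Soc.} 133 (2005).

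\bibitem{BP07} L. Barreira and Ya. Pesin, \textit{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem{Bow72} R. Bowen, One-dimensional hyperbolic sets for flows, \textit{J. Differential Equations} 12 (1972).

\bibitem{BLY} D. Burguet, C. Luo and D. Yang, Effective SPR property for surface diffeomorphisms and three-dimensional vector fields, preprint.

\bibitem{BCL} J. Buzzi, S. Crovisier and Y. Lima, Symbolic dynamics for large non-uniformly hyperbolic sets of three dimensional flows, arXiv:2307.14319.

\bibitem{BCLLY} J. Buzzi, S. Crovisier, Y. Lima, C. Luo and D. Yang, Symbolic dynamics for non-uniformly hyperbolic flows, arXiv:2608.14095.

\bibitem{BCS22} J. Buzzi, S. Crovisier and O. Sarig, Measures of maximal entropy for surface diffeomorphisms, \textit{Ann. of Math.} 195 (2022).

\bibitem{BCS25} J. Buzzi, S. Crovisier and O. Sarig, Strong positive recurrence and exponential mixing for diffeomorphisms, arXiv:2501.07455.

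\bibitem{CS09} V. Cyr and O. Sarig, Spectral gap and transience for Ruelle operators on countable Markov shifts, \textit{Comm. Math. Phys.} 292 (2009).

\bibitem{Dol98} D. Dolgopyat, On decay of correlations in Anosov flows, \textit{Ann. of Math.} 147 (1998).

\bibitem{DJ18} S. Dyatlov and L. Jin, Dolgopyat's method and the fractal uncertainty principle, \textit{Anal. PDE} 11 (2018).

\bibitem{FMT07} M. Field, I. Melbourne and A. T\"or\"ok, Stability of mixing and rapid mixing for hyperbolic flows, \textit{Ann. of Math.} 166 (2007).

\bibitem{GY18} S. Gan and D. Yang, Morse-Smale systems and horseshoes for three dimensional singular flows, \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem{Kha23} O. Khalil, Exponential mixing via additive combinatorics, arXiv:2305.00527.

\bibitem{Lec24} G. Leclerc, Nonlinearity, fractals, Fourier decay: harmonic analysis of equilibrium states for hyperbolic dynamical systems, arXiv:2410.15476; and On fluctuations of Birkhoff sums, notes.

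\bibitem{LL26} M. Li and X. Liu, Thermodynamic formalism for singular flows, arXiv:2604.26936.

\bibitem{Liv04} C. Liverani, On contact Anosov flows, \textit{Ann. of Math.} 159 (2004).

\bibitem{LY26} C. Luo and D. Yang, Strong positive recurrence for potential and exponential mixing of equilibrium states of surface diffeomorphisms, arXiv:2602.04275.

\bibitem{NT07} M. Nicol and A. T\"or\"ok, Whitney regularity for solutions to the coboundary equation on Cantor sets, \textit{Math. Phys. Electron. J.} 13 (2007), Paper 6.

\bibitem{Pol85} M. Pollicott, On the rate of mixing of Axiom A flows, \textit{Invent. Math.} 81 (1985).

\bibitem{Rue83} D. Ruelle, Flots qui ne m\'elangent pas exponentiellement, \textit{C. R. Acad. Sci. Paris} 296 (1983).

\bibitem{Sar03} O. Sarig, Existence of Gibbs measures for countable Markov shifts, \textit{Proc. Amer. Math. Soc.} 131 (2003).

\bibitem{Tsu18} M. Tsujii, Exponential mixing for generic volume-preserving Anosov flows in dimension three, \textit{J. Math. Soc. Japan} 70 (2018).

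\bibitem{TZ23} M. Tsujii and Z. Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, \textit{Ann. of Math.} 197 (2023).

\bibitem{Zan25} Y. Zang, Measures of maximal entropy for $C^\infty$ three-dimensional flows, arXiv:2503.21183.

\end{thebibliography}

\end{document}
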